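\documentclass{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{recollect}[thm]{Recollection}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{thm}

\newcommand{\bG}{\mathbb G}
\newcommand{\bB}{\mathbb B}
\newcommand{\bU}{\mathbb U}
\newcommand{\bT}{\mathbb T}
\newcommand{\bV}{\mathbb V}
\newcommand{\bC}{\mathbb C}
\newcommand{\Gr}{\mathbb G_{(r)}}
\newcommand{\cT}{\mathcal T}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cP}{\mathcal P}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fm}{\mathfrak m}
\newcommand{\ul}{\underline}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
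\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\tp}{top}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}

\begin{document}

\title[Support Varieties and Tensor Cells]{Support Varieties and Tensor Cells of Tilting Modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider tilting modules for a simple, simply connected algebraic group $\bG$ in characteristic $p>0$. For every $p$, we show that Friedlander's supports $\Pi(\bG)_T$ decide whether one tilting module lies in the thick tensor ideal generated by another.

For $p>4h$ (with larger bounds in types $E_7$ and $E_8$), we then classify the tensor cells of tilting modules, or equivalently the antispherical right $p$-cells. They correspond bijectively to conjugacy classes of finite sequences of commuting good homomorphisms $SL_2\to\bG$ which fix no nonzero nilpotent element of the Lie algebra. The cell of a tilting module is determined by the vanishing of its character at explicit elements of finite order.
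\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The aim of this paper is to classify the tensor cells of tilting modules for a simple, simply connected algebraic group $\bG$ over an algebraically closed field $k$ of characteristic $p>0$. For a tilting module $T$, let $\langle T\rangle$ denote the class of direct summands of the modules $T\otimes T'$ with $T'$ tilting. Two indecomposable tilting modules $Q,Q'$ belong to the same \emph{cell} if $\langle Q\rangle=\langle Q'\rangle$. The indecomposable objects of any thick tensor ideal of tilting modules form a union of cells.

For quantum groups at a root of unity in characteristic $0$, V.~Ostrik \cite{O} identified these cells with antispherical Kazhdan--Lusztig cells. There are thus finitely many, indexed by nilpotent orbits, and R.~Bezrukavnikov \cite{Be} showed that the orbit is given by the support variety. For $\bG$ there are infinitely many cells. They were studied by H.~Andersen \cite{A} and T.~Rasmussen \cite{R}. P.~Achar, W.~Hardesty and S.~Riche \cite{AHR1} identified them, for $p$ larger than the Coxeter number $h$, with the antispherical right $p$-cells of the affine Weyl group. Humphreys' conjecture, established in \cite{H}, \cite{AHR1}, \cite{AH}, computes supports over the first Frobenius kernel, but this invariant takes only finitely many values. In \cite{AHR2}, Achar, Hardesty and Riche put forward a conjectural picture in which a cell is given by a nilpotent orbit together with a cell for its reductive centralizer. To our knowledge, the cells have not previously been classified for any family of groups of unbounded rank.

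We prove a classification of this recursive form. Let $\fg$ be the Lie algebra of $\bG$. Call a homomorphism $SL_2\to\bG$ \emph{good} if its diagonal cocharacter has weights at most $2h-2$ on $\fg$. A \emph{skeleton} is a sequence $\varphi=(\varphi_0,\varphi_1,\ldots)$ of good homomorphisms with commuting images, almost all trivial. It is \emph{distinguished} if it fixes no nonzero nilpotent element of $\fg$. The diagonal cocharacters $\tau_s$ of the $\varphi_s$ give a rational cocharacter $\gamma_\varphi=\sum_s p^{-s}\tau_s$, and thus a grading $M=\bigoplus_{w\in\mathbb Q}M_w$ of each $\bG$-module $M$. We set
$$d_\varphi(M)\ =\ \sum_w \dim(M_w)\,e^{\pi i w/p}.$$

\begin{thm}\label{thm:intro}
Assume that $p>4h$, that $p>96$ in type $E_7$, and that $p>270$ in type $E_8$. For each distinguished skeleton $\varphi$ there is an indecomposable tilting module $Q$ such that, for all tilting modules $T$,
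$$d_\varphi(T)\neq0\quad\iff\quad Q\in\langle T\rangle .$$
Sending $\varphi$ to the cell of $Q$ is a bijection from the set of conjugacy classes of distinguished skeleta to the set of cells.
\end{thm}

For example, the cells of $SL_n$ are indexed by the multiplicity free $n$-dimensional representations of $SL_2\times SL_2\times\cdots$ in characteristic $0$ (Example \ref{ex:SLn}).

Our starting point is an idea of E.~Friedlander \cite{F2}. One studies a tensor ideal of $\bG$-modules through all of the Frobenius kernels $\Gr$ at once, using supports $\Pi(\bG)_M=\varinjlim_r\Pi(\Gr)_M$ whose points are sequences of commuting nilpotent elements of $\fg$. There are three obstacles to applying this idea. Frobenius kernels classify only those ideals which are ``$(r)$-complete''. The varieties of commuting nilpotent sequences are far too large to index cells. Finally, one must produce tilting modules with prescribed behavior without knowing their characters.

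We overcome the first obstacle in Section \ref{sec:supports}. Theorem \ref{thm:complete} shows, for all $p$, that $T\in\langle T'\rangle$ if and only if $\Pi(\bG)_T\subset\Pi(\bG)_{T'}$. In Section \ref{sec:valuation}, we attach to each cell a function $a_Q$ on bounded complexes of $\bG$-modules which turns tensor products into sums.

Section \ref{sec:skeleta} treats the second obstacle. We degenerate an arbitrary commuting nilpotent sequence to a skeleton, and we prove in Theorem \ref{thm:purity} that tilting modules do not detect this degeneration. It follows that every cell arises from a skeleton.

In Section \ref{sec:vanishing}, we construct for each skeleton a complex whose tensor products satisfy a sharp bound on good filtration dimension. These complexes are used twice in Section \ref{sec:classify}. They enable us to recover $\gamma_\varphi$ from $a_Q$ (Theorem \ref{thm:formula}), and the tilting modules we seek appear in their tilting resolutions (Theorem \ref{thm:main}). Section \ref{sec:questions} records what we do not prove. In particular, we give neither a closed formula for the partial order on cells nor a list of the highest weights in each cell.

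Throughout, $\bG$ is semisimple and simply connected; from Section \ref{sec:skeleta} on it is simple. Modules are finite dimensional unless we say otherwise, and $D^b(\bG)$ is their bounded derived category. We fix a maximal torus $\bT$ with weight lattice $\Lambda$, Weyl group $W$ and positive roots $\Phi^+$. The Borel subgroup $\bB=\bT\bU$ contains the \emph{positive} root subgroups. We write $\Delta(\lambda)$, $\nabla(\lambda)$, $T(\lambda)$ for the Weyl, induced and indecomposable tilting modules, $St_j$ for the $j$-th Steinberg module, and $N^{(r)}$ for the $r$-th Frobenius twist of $N$. A rational $W$-invariant inner product identifies rational cocharacters with rational weights, and $\|N\|$ denotes the largest norm of a weight of $N$.

\section{Supports of tilting modules}\label{sec:supports}

In this section, we recall the facts we need about tilting complexes and supports, and then prove that supports detect thick ideals of tilting modules. No condition is placed on $p$.

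\begin{recollect}\label{rec:tilt}
{\rm(See \cite[II.E]{J}, \cite{Gr1}.)} The category $\cT$ of tilting modules is closed under tensor products, duals and summands. The characters of the $T(\lambda)$ form a basis of $\mathbb Z[\Lambda]^W$. Contravariant duality is a monoidal anti-equivalence $T\mapsto T^\dagger$ of $\cT$ with $T^\dagger\simeq T$.

The functor $K^b(\cT)\to D^b(\bG)$ is a monoidal equivalence. Each object $C$ is represented by a complex $C_{min}$ of tilting modules, unique up to isomorphism, in which no component of a differential is an isomorphism between indecomposable summands.
\end{recollect}

We denote by $\tp(C)$ the largest degree in which $C_{min}$ is nonzero. This is the good filtration dimension of \cite{FPa}:
\begin{equation}\label{eqn:top}
\tp(C)\ =\ \max\{\,i:\ \Ext^i_\bG(\Delta(\nu),C)\neq0\text{ for some dominant }\nu\,\}.
\end{equation}
Indeed, these groups vanish for $i>a=\tp(C)$. If they all vanished for $i=a$, then the inclusion $C^a_{min}[-a]\to C_{min}$ would be null-homotopic, contradicting minimality.

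\begin{defn}
A \emph{thick ideal} of $\cT$ is a full subcategory closed under finite sums, summands, and tensor products with arbitrary objects of $\cT$. For $Q\in\cT$ indecomposable, we set
$$\cP_Q\ =\ \{\,T\in\cT:\ Q\notin\langle T\rangle\,\}.$$
For a thick ideal $\cI$, we denote by $\widetilde\cI$ the class of $C\in D^b(\bG)$ such that all terms of $C_{min}$ lie in $\cI$.
\end{defn}

\begin{prop}\label{prop:ideals}
Let $\cI$ be a thick ideal and let $Q,Q'\in\cT$ be indecomposable.
\begin{enumerate}
\item $\cI=\langle T\rangle$ for some $T\in\cT$.
\item $\cP_Q$ is the largest thick ideal not containing $Q$, and it is nonzero. Moreover, $\cP_Q=\cP_{Q'}$ if and only if $Q$ and $Q'$ lie in the same cell.
\item {\rm(Compare \cite{Gr2}.)} $\widetilde\cI$ is a thick tensor ideal of $D^b(\bG)$.
\end{enumerate}
\end{prop}

\begin{proof}
The characters of the objects of $\cI$ span an ideal of the Noetherian ring $\mathbb Z[\Lambda]^W$, and this ideal determines $\cI$. Thus thick ideals satisfy the ascending chain condition, which gives (1).

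The Krull--Schmidt theorem shows that $\cP_Q$ is closed under sums. It contains $St_r$ for large $r$, because the objects of $\langle St_r\rangle$ are projective over $\Gr$ and so have dimension divisible by $p^r$. The rest of (2) is immediate.

Minimal complexes remain minimal modulo the maps which factor through $\cI$. Hence $\widetilde\cI$ is the kernel of the tensor triangulated functor $K^b(\cT)\to K^b(\cT/\cI)$.
\end{proof}

\begin{recollect}\label{rec:support}
{\rm(See \cite{FPe}, \cite{BIKP}, \cite{F2}.)} The support $\Pi(\Gr)_M$ of a $\Gr$-module $M$ is the closed subset of the projective variety $\Pi(\Gr)$ consisting of the classes of $\pi$-points at which $M$ is not free. Supports take sums to unions and tensor products to intersections. If $\Pi(\Gr)_M\subset\Pi(\Gr)_{M'}$, then $M$ lies in the thick tensor ideal of the stable module category generated by $M'$.

For a $\bG$-module $M$, the union $\Pi(\bG)_M=\varinjlim_r\Pi(\Gr)_M$ meets $\Pi(\Gr)$ in $\Pi(\Gr)_M$.
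\end{recollect}

If $M'\neq0$, the thick tensor ideal of $D^b(\Gr)$ generated by $M'$ contains the free module $M'\otimes k\Gr$, and hence all perfect complexes. In this case, the statement about ideals therefore also holds in $D^b(\Gr)$.

The following theorem says that, as far as tilting modules are concerned, the ideals $\widetilde\cI$ are $(r)$-complete in the sense of \cite{F2}.

\begin{thm}\label{thm:complete}
Let $T,T'$ be tilting modules with $T'\neq0$. Then $T\in\langle T'\rangle$ if and only if $\Pi(\bG)_T\subset\Pi(\bG)_{T'}$.
\end{thm}

\begin{proof}
The containment of supports is clearly necessary. Suppose that it holds but that $T\notin\cI=\langle T'\rangle$.

Let $I\subset\bC[\Lambda]^W$ be the span of the characters of the objects of $\cI$. Then $\ch T\notin I$, so the ideal $\{f: f\cdot\ch T\in I\}$ is proper and vanishes at some $z\in\Hom(\Lambda,\bC^\times)$. Up to a unit,
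$$\ch St_j^{(r)}\ =\ \prod_{\alpha\in\Phi^+}\frac{1-e^{-p^{r+j}\alpha}}{1-e^{-p^r\alpha}} .$$
This can vanish at $z$ only if some $\alpha(z)$ is a root of unity of order $p^i$ with $i>r$. Choose $r>0$ so large that this does not happen. Since the Euler characteristic of any object of $\widetilde\cI$ lies in $I$, we conclude that
\begin{equation}\label{eqn:notin}
T\otimes St_j^{(r)}\ \notin\ \widetilde\cI\qquad\text{for all } j.
\end{equation}

Let $\xi:Y\to k$ be the fiber of $k\to T'\otimes T'^*$, so that $\xi\otimes T'=0$. The objects of $D^b(\Gr)$ annihilated by some $\xi^{\otimes n}$ form a thick tensor ideal \cite[\S2]{Ba}. By Recollection \ref{rec:support}, the map $f=\xi^{\otimes n}\otimes T$ is therefore zero in $D^b(\Gr)$ for some $n$.

Induction from $\Gr$ to $\bG$ is exact, and $\ind_{\Gr}^\bG k=k[\bG]^{(r)}$. Hence $f$ becomes zero over $\bG$ after composition with $T\to T\otimes k[\bG]^{(r)}$. It already does so after composition with $T\to T\otimes E^{(r)}$ for some finite dimensional submodule $E\subset k[\bG]$ containing $k$.

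For $j$ large, $(E/k)^*\otimes St_j$ has a good filtration, by the tensor identity and Kempf's vanishing theorem. Then $\Ext^1_\bG(E/k,St_j\otimes St_j^*)=0$, so that $k\to St_j\otimes St_j^*$ extends to $E$. By adjunction, $f\otimes St_j^{(r)}=0$ in $D^b(\bG)$. Consequently, $T\otimes St_j^{(r)}$ is a summand of $cone(\xi^{\otimes n})\otimes T\otimes St_j^{(r)}$. This object lies in $\widetilde\cI$ because $cone(\xi)=T'\otimes T'^*$ does, contradicting (\ref{eqn:notin}).
\end{proof}

\section{The valuation associated to a cell}\label{sec:valuation}

In this section, we fix an indecomposable tilting module $Q$ and measure the length of a tilting complex as seen from the cell of $Q$. Again $p$ is arbitrary.

Since $\Hom(Q,Q)$ is a local ring, there is a largest tensor ideal of morphisms $\cJ$ in $\cT$ which does not contain $id_Q$. We write $\ol\cT=\cT/\cJ$ and denote its morphism spaces by $\ol\Hom$. The objects which become zero in $\ol\cT$ are those of $\cP_Q$. The following proposition is a form of the theory of modified traces and Duflo involutions developed in \cite{GKP}, \cite{HW}, \cite{CEO}; we include the short proof.

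\begin{prop}\label{prop:trace}
The category $\ol\cT$ has the following properties.
\begin{enumerate}
\item The tensor product of two nonzero morphisms is nonzero.
\item For $Y\in\langle Q\rangle$, there are isomorphisms $\ol\Hom(A,Y)\simeq\ol\Hom(Y,A)^*$, natural in $A\in\cT$.
\item Let $Y\in\langle Q\rangle$ be indecomposable and not in $\cP_Q$, and let $f:A\to Y$ be a map in $\cT$ which is not a split epimorphism. Then $g\circ f=0$ for some nonzero $g\in\ol\Hom(Y,Y)$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $g:A\to k$ be a map in $\cT$. An endomorphism of $Q$ lies in the tensor ideal generated by $g$ if and only if it factors through $g\otimes Q$. Thus $g\notin\cJ$ if and only if $g\otimes Q$ is a split epimorphism. This condition is preserved by tensor products of maps to $k$, and (1) follows by adjunction.

Consider the contravariant functor $F=\ol\Hom(-,k)$ on $\langle Q\rangle$. It is nonzero, since it contains the evaluation map of $Q$. Let $g:A\to k$ be a map not in $\cJ$, and let $g':A'\to k$ be any map with $A'\in\langle Q\rangle$. Then $g\otimes A'$ has a section $s$, and
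$$g'\ =\ g'\circ(g\otimes A')\circ s\ =\ g\circ(A\otimes g')\circ s .$$
So every nonzero element generates $F$; that is, $F$ is simple.

The ideal $\cJ$ is stable under $\dagger$, so that $\ol\Hom(k,A)\simeq F(A^\dagger)$. Hence $F'=\ol\Hom(k,-)^*$ is also a simple contravariant functor on $\langle Q\rangle$, and it is nonzero on the same indecomposable objects as $F$. A simple functor which is nonzero on an indecomposable object $D$ is the unique simple quotient of $\Hom(-,D)$. Therefore $F\simeq F'$, and evaluating on $A\otimes Y^*$ gives (2).

In (3), the map $f_*:\ol\Hom(Y,A)\to\ol\Hom(Y,Y)$ has image in the maximal ideal, so it is not surjective. By (2), $f^*:\ol\Hom(Y,Y)\to\ol\Hom(A,Y)$ is not injective.
\end{proof}

\begin{defn}
For $C\in D^b(\bG)$, let $a_Q(C)$ be the largest $i$ such that the degree $i$ term of $(C\otimes Q)_{min}$ is not in $\cP_Q$. If there is no such $i$, we set $a_Q(C)=-\infty$.
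\end{defn}

\begin{thm}\label{thm:valuation}
Let $C,C'\in D^b(\bG)$.
\begin{enumerate}
\item $a_Q(C\otimes C')=a_Q(C)+a_Q(C')$.
\item $a_Q(C)\le\tp(C)$, with equality if $Q$ is a summand of the top term of $C_{min}$.
\end{enumerate}
\end{thm}

\begin{proof}
Let $a'(C)$ be the largest $i$ for which there is a nonzero map $C\to Y[-i]$ in $K^b(\ol\cT)$ with $Y\in\langle Q\rangle$. Every such $Y$ is a summand of $Y'\otimes Q^*$ for some $Y'\in\langle Q\rangle$. By adjunction, $a'(C\otimes Q)=a'(C)$.

Put $D=(C\otimes Q)_{min}$ and $a=a_Q(C)$. In $\ol\cT$, the complex $D$ vanishes in degrees above $a$, so $a'(C)\le a$. Suppose that $a$ is finite, and choose an indecomposable summand $Y$ of $D^a$ not in $\cP_Q$. By minimality and Proposition \ref{prop:trace}(3), there is a nonzero map $g:D^a\to Y$ in $\ol\cT$ whose composition with $D^{a-1}\to D^a$ is zero. This chain map is not null-homotopic, since $D^{a+1}=0$ in $\ol\cT$. Thus $a'=a_Q$. The same argument, applied to $C_{min}$ with $Y=Q$, proves (2).

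Let $D'$ and $g'$ be the corresponding data for $C'$. The complex $D\otimes D'$ represents $C\otimes C'\otimes Q\otimes Q$, and in $\ol\cT$ it vanishes in degrees above $a_Q(C)+a_Q(C')$. If this number is finite, then $g\otimes g'$ is a chain map in that degree, nonzero by Proposition \ref{prop:trace}(1). This proves (1).
\end{proof}

\begin{cor}\label{cor:square}
If $S$ is a self-dual $\bG$-module such that $S\otimes S$ is tilting, then $S$ is tilting.
\end{cor}

\begin{proof}
Take $Q$ to be a summand of the top term of $S_{min}$. Then $2\tp(S)=a_Q(S\otimes S)\le0$. By (\ref{eqn:top}), $S$ has a good filtration, and so does $S^*\simeq S$.
\end{proof}

\section{Skeleta of 1-parameter subgroups}\label{sec:skeleta}

From now on, $\bG$ is simple and $p$ satisfies the hypotheses of Theorem \ref{thm:intro}. We first establish the elementary properties of skeleta. We then show in Theorem \ref{thm:purity} that, for tilting modules, every closed point of $\Pi(\Gr)$ can be replaced by a skeleton.

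\begin{recollect}\label{rec:exp}
{\rm(See \cite{Se}, \cite{M1}.)} There is a $\bG$-equivariant map $\exp$ from the nilpotent elements of $\fg$ to $\bG$. It is a morphism on the Lie algebra of each maximal unipotent subgroup, and $\Ad\exp(tY)=\sum_{i\le 2h-2}t^i(\ad Y)^i/i!$. Each $t\mapsto\exp(tY)$ is a homomorphism, and commuting elements have commuting exponentials.

{\rm(See \cite{SFB1}, \cite{SFB2}, \cite{F1}, \cite{F2}.)} For a sequence $\ul B=(B_0,\ldots,B_{r-1})$ of commuting nilpotent elements of $\fg$, set
$$\psi_{\ul B}(t)=\prod_{s<r}\exp(t^{p^{r-1-s}}B_s),\qquad \Theta_{\ul B}=(\psi_{\ul B})_*(u_{r-1})\in k\Gr,$$
where $u_j\in k\bG_a$ reads off the coefficient of $t^{p^j}$. Every closed point of $\Pi(\Gr)$ is represented by some $\Theta_{\ul B}$. Appending zeros to $\ul B$ does not change $\Theta_{\ul B}$. If a $\bG_{a(r)}$-module is free over $k[u_{r-1}]/u_{r-1}^p$, then so is its tensor product with any other $\bG_{a(r)}$-module.
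\end{recollect}

We say that $M$ is \emph{free at} $\ul B$ if it is a free module over $k[\Theta]/\Theta^p$, with $\Theta$ acting as $\Theta_{\ul B}$.

A good homomorphism $\sigma$ has a diagonal cocharacter $\tau$, and its differential gives an $\mathfrak{sl}_2$-triple $(e,x,f)$ in $\fg$. Every nilpotent $e\in\fg$ arises in this way \cite{Se}, \cite{M2}. We shall often use that a module for a product of copies of $SL_2$, whose weights for each factor are less than $p$, is semisimple and tilting. In particular, $\fg$ is semisimple under any skeleton.

\begin{prop}\label{prop:good}
Let $\sigma$ be a good homomorphism with triple $(e,x,f)$.
\begin{enumerate}
\item $\sigma$ maps the two root subgroups of $SL_2$ by $t\mapsto\exp(te)$ and $t\mapsto\exp(tf)$, and it is determined by $(e,x)$. The dominant conjugate of $\tau$ takes values at most $2$ on the simple roots.
\item Let $\varphi$ be a skeleton, with fixed subalgebra $\fh=\fg^\varphi$. If $e\in\fh$, then $\sigma$ can be chosen, without changing $e$, to commute with $\varphi$.
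\end{enumerate}
\end{prop}

\begin{proof}
The $SL_2$-module $\fg$ is a sum of simple modules of highest weight at most $2h-2$. The formulas for the root subgroups therefore hold in the adjoint representation, and hence in $\bG$. The element $f$ is determined by $(e,x)$, because $-2$ is not an eigenvalue of $\ad x$ on the centralizer $\fg^e$. If $\tau$ were dominant with value greater than $2$ on a simple root, then the corresponding root vector would be killed by $\ad f$, which is impossible in positive weight.

For (2), write $\fg=\fh\oplus\fm$, where $\fm$ is the sum of the nontrivial simple submodules for $\varphi$. Then $[\fh,\fm]\subset\fm$. The $\fh$-component $x'$ of $x$ lies in $[e,\fg]$ and satisfies $[x',e]=2e$. So $x'-x$ lies in $\fg^e_{>0}$, the part of $\fg^e$ of positive $\tau$-weight. Since $\ad x$ is invertible on $\fg^e_{>0}$, conjugating successively by exponentials of its homogeneous elements carries $x$ to $x'$. We may thus assume that $x\in\fh$. The $\fh$-component of $f$ then satisfies the same relations as $f$, so $f\in\fh$. Finally, $\exp(te)$ and $\exp(tf)$ commute with $\varphi$ by equivariance.
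\end{proof}

Thus a skeleton is distinguished if and only if no nontrivial good homomorphism commutes with it. We say that $\varphi$ has \emph{length} $\le r$ if $\varphi_s$ is trivial for $s\ge r$, and that $\varphi$ is \emph{normalized} if all $\tau_s$ take values in $\bT$ and $\gamma_\varphi$ is dominant. Every skeleton is conjugate to a normalized one. We write $e_s$ for the nilpotent element attached to $\varphi_s$.

\begin{prop}\label{prop:digits}
Let $\varphi,\varphi'$ be normalized skeleta.
\begin{enumerate}
\item If $\gamma_\varphi=\gamma_{\varphi'}$, then $\varphi$ and $\varphi'$ are conjugate.
\item If $\varphi$ is distinguished, there is a $\delta>0$, depending only on $\varphi$, such that the same conclusion holds whenever $|\gamma_\varphi-\gamma_{\varphi'}|<\delta$.
\end{enumerate}
\end{prop}

\begin{proof}
If $s$ is the first index with $\tau_s\ne\tau'_s$, then some root $\alpha$ satisfies
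$$|(\alpha,\gamma_\varphi-\gamma_{\varphi'})|\ \ge\ p^{-s}\Big(1-\frac{4h-4}{p-1}\Big)\ \ge\ p^{-s}/h .$$
So for any given $r$, we have $\tau_s=\tau'_s$ for all $s<r$ as soon as $|\gamma_\varphi-\gamma_{\varphi'}|$ is small enough. We show that we can then conjugate $\varphi'$ so that $\varphi_s=\varphi'_s$ for all $s<r$. This proves (1). It also proves (2): take $r$ to bound the length of $\varphi$, so that the remaining $\varphi'_s$ commute with $\varphi$ and are trivial.

Assume that $\varphi_j=\varphi'_j$ for $j<s$. Let $\fm\subset\fg$ be the subspace fixed by $\varphi_0,\ldots,\varphi_{s-1}$ and $\tau_{s+1},\ldots,\tau_{r-1}$, graded by $\tau_s$. Let $L$ be the centralizer in $\bG$ of these homomorphisms and of $\tau_s$. As $p$ is very good, the Lie algebra of $L$ is $\fm_0$ \cite[Thm 1.2]{BMRT}. Both $\varphi_s$ and $\varphi_s'$ preserve $\fm$, so $[\fm_0,e_s]=\fm_2=[\fm_0,e'_s]$. The $L$-orbits of $e_s$ and $e'_s$ are thus open in $\fm_2$, and so they coincide. After conjugating $\varphi'$ by an element of $L$, Proposition \ref{prop:good}(1) gives $\varphi_s=\varphi'_s$.
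\end{proof}

Let $\varphi$ have length $\le r$, and set $\Theta_\varphi=\Theta_{(e_0,\ldots,e_{r-1})}$. This operator has degree $2$ for the grading given by $\gamma_\varphi$. We shall keep track of this grading on Tate cohomology.

\begin{defn}\label{defn:wt}
Let $C$ be a bounded complex of $\mathbb Q$-graded modules over $k[\Theta]/\Theta^p$, where $\Theta$ has degree $2$. Its Tate cohomology groups $\widehat H^i(C)$ are graded, and the periodicity $\widehat H^i\simeq\widehat H^{i+2}$ lowers degrees by $2p$. We define the \emph{centered weight} of a class in $\widehat H^i(C)$ of degree $w$ to be $w+pi$. We denote by $\wt(C)$ the set of centered weights of nonzero classes.
\end{defn}

We have $\wt(C[-i])=\wt(C)+pi$, and $\wt(C)\subset\wt(C')\cup\wt(C'')$ for an exact triangle $C'\to C\to C''$. For $C\in D^b(\bG)$, we write $\wt_\varphi(C)$ for the finite set obtained from $\Theta_\varphi$ and $\gamma_\varphi$, and we extend $d_\varphi$ to complexes as an Euler characteristic. If $\wt_\varphi(C)$ is empty, then $C$ is a perfect graded complex. Its graded Euler characteristic is then divisible by $1+q^2+\cdots+q^{2p-2}$, which vanishes at $q=e^{\pi i/p}$. Thus
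\begin{equation}\label{eqn:nonzero}
d_\varphi(C)\ne0\quad\Longrightarrow\quad\wt_\varphi(C)\ne\emptyset .
\end{equation}

The use of such specializations of characters to bound supports goes back to \cite{NPV}. The numbers $d_\varphi(T)$ below are Frobenius--Perron dimensions in products of the categories constructed in \cite{BEO}, although we shall not need this.

\begin{prop}\label{prop:dphi}
Let $\varphi$ be a skeleton of length $\le r$, and let $T$ be a tilting module.
\begin{enumerate}
\item The restriction of $T$ along $\varphi:SL_2^{\times r}\to\bG$ is a sum of modules of the form $T(m_0)\boxtimes\cdots\boxtimes T(m_{r-1})$.
\item We have $d_\varphi(T)\ge0$, and the following are equivalent: $d_\varphi(T)=0$; $T$ is free at $(e_0,\ldots,e_{r-1})$; each summand in {\rm(1)} has $m_s\ge p^{s+1}-1$ for some $s$.
\item There is a constant $b$, independent of $T$, such that $\wt_\varphi(T)\subset[-b,b]$.
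\end{enumerate}
\end{prop}

\begin{proof}
Each $T(\lambda)$ is a summand of a tensor product of modules $T(\omega)$ with $\omega$ fundamental, so it suffices to prove (1) for these. By Proposition \ref{prop:good}(1), the weights of $\tau_s$ on $T(\omega)$ are at most $(\omega,2\rho^\vee)$. In types $G_2,F_4,E_6,E_7,E_8$, this number is at most $10,42,42,96,270$ respectively, and so is less than $p$.

In the classical types, the natural module $V$ has $\tau_s$-weights at most $h$ and dimension less than $p$. So $V$ and its exterior powers restrict to tilting modules. In types $B$ and $D$, the full spin module is self-dual and its tensor square is a summand of the exterior algebra of $V$. It restricts to a tilting module by Corollary \ref{cor:square}, applied to $SL_2^{\times r}$. Every $T(\omega)$ is a summand of one of these modules.

Consider now a summand as in (1). On the factor $T(m_s)$, the element $u_{r-1}$ acts as $u_s$ of the upper root subgroup. If $m_s\ge p^{s+1}-1$, this factor is projective over the $(s+1)$-st Frobenius kernel of $SL_2$ \cite[II.E.8]{J}. The summand is then free by Recollection \ref{rec:exp}, and it contributes $0$ to $d_\varphi(T)$.

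Suppose instead that $m_s<p^{s+1}-1$ for all $s$. A Weyl factor $\Delta(m)$ of $T(m_s)$ contributes $\sin((m+1)\theta)/\sin\theta>0$, where $\theta=\pi/p^{s+1}$. So the summand contributes a positive number to $d_\varphi(T)$, and it is not free by (\ref{eqn:nonzero}). This proves (2). There are only finitely many isomorphism types of summands of this second kind, which proves (3).
\end{proof}

It follows that
$$\cP_\varphi\ =\ \{\,T\in\cT:\ d_\varphi(T)=0\,\}$$
is a thick ideal of $\cT$.

\begin{thm}\label{thm:purity}
For each sequence $\ul B=(B_0,\ldots,B_{r-1})$ of commuting nilpotent elements of $\fg$, there is a skeleton $\varphi$ such that a tilting module is free at $\ul B$ if and only if it lies in $\cP_\varphi$.
\end{thm}

\begin{proof}
We first construct $\varphi$. Set $B_j^0=B_j$. Suppose we have chosen $\varphi_0,\ldots,\varphi_{s-1}$, together with commuting nilpotent elements $B^s_s,\ldots,B^s_{r-1}$ which they fix. Put $e_s=B_s^s$, and choose $\varphi_s$ by Proposition \ref{prop:good}(2). For $j>s$, the element $B_j^s$ centralizes $e_s$, so it has only nonnegative $\tau_s$-weights. Its component $B_j^{s+1}=\lim_{z\to0}\Ad\tau_s(z)B_j^s$ of weight zero is fixed by $\varphi_0,\ldots,\varphi_s$. These limits are again nilpotent and commute.

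Write $\gamma=\gamma_\varphi$. For $s<j$, the difference $B^s_j-B^{s+1}_j$ is fixed by $\tau_0,\ldots,\tau_{s-1}$ and has positive $\tau_s$-weights. Its $\gamma$-weights are therefore at least
$$p^{-s}\Big(1-\frac{2h-2}{p-1}\Big)\ >\ \frac{p^{-s}}2\ >\ 2p^{-j}.$$
Hence $B_j$ is the sum of $e_j$, which has $\gamma$-weight $2p^{-j}$, and terms of larger $\gamma$-weight. Let $\tilde\gamma$ be the cocharacter $p^{r-1}\gamma$, and set
$$B_j(c)\ =\ c^{-2p^{r-1-j}}\Ad\tilde\gamma(c)\,B_j .$$
This is a polynomial family of commuting sequences lying in the part of $\fg$ of positive $\gamma$-weight. It satisfies $B_j(0)=e_j$ and $B_j(1)=B_j$. For $c\ne0$, the operator $\Theta_{\ul B(c)}$ is conjugate to a nonzero multiple of $\Theta_{\ul B}$. Since freeness is an open condition, every module which is free at $\ul B(0)$ is free at $\ul B$.

Conversely, suppose that a tilting module $T$ is free at $\ul B$ but not at $\ul B(0)$. For $n\ge1$, consider
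$$M\ =\ T^{\otimes n}\otimes k[c_1,\ldots,c_n],$$
with $\bG_{a(r)}$ acting on the $i$-th factor $T$ through $\psi_{\ul B(c_i)}$. We grade $T$ by $\gamma$ and give each $c_i$ the negative degree $-p^{1-r}$. Then $\Theta=u_{r-1}$ acts on $M$ homogeneously with degree $2$.

By Recollection \ref{rec:exp}, the fiber of $M$ is free over $k[\Theta]/\Theta^p$ at each point where some $c_i\ne0$. By Nakayama's lemma, the finitely generated $k[c_1,\ldots,c_n]$-modules $\widehat H^i(M)$ are supported at the origin, and so are finite dimensional.

Put $M_j=M/(c_1,\ldots,c_j)M$. We have long exact sequences
$$\cdots\to\widehat H^{i-1}(M_j)\to\widehat H^i(M_{j-1})\xrightarrow{\ c_j\ }\widehat H^i(M_{j-1})\to\widehat H^i(M_j)\to\cdots .$$
The module $M_n$ is $T^{\otimes n}$ with the operator $\Theta_\varphi$, and $d_\varphi(T^{\otimes n})>0$. Thus each $\wt(M_j)$ is finite and nonempty. A class for $M_{j-1}$ of largest centered weight is not divisible by $c_j$, so it survives in $M_j$. A class of smallest centered weight $w$ is killed by $c_j$, so it is the image of a class for $M_j$ of centered weight $w-p-p^{1-r}$. Therefore
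$$\max\wt(M_j)\ge\max\wt(M_{j-1}),\qquad\min\wt(M_j)\le\min\wt(M_{j-1})-p .$$
So $\wt_\varphi(T^{\otimes n})$ has diameter at least $np$. For large $n$, this contradicts Proposition \ref{prop:dphi}(3).
\end{proof}

\begin{cor}\label{cor:exists}
For each indecomposable tilting module $Q$, there is a skeleton $\varphi$ with $\cP_Q=\cP_\varphi$.
\end{cor}

\begin{proof}
By Proposition \ref{prop:ideals}, $\cP_Q=\langle T'\rangle$ for some $T'\ne0$. By Theorem \ref{thm:complete}, some $\Pi(\Gr)$ has a closed point in the support of $Q$ but not in that of $T'$. Theorem \ref{thm:purity} then gives a skeleton $\varphi$ with $T'\in\cP_\varphi$ and $Q\notin\cP_\varphi$. Thus $\cP_Q\subset\cP_\varphi$, and equality holds by the maximality of $\cP_Q$.
\end{proof}

We conclude this section with a lower bound for the lengths of tilting complexes. For a nonzero module $N$, we denote by $m_\gamma(N)$ its largest $\gamma$-weight.

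\begin{prop}\label{prop:lower}
Let $\varphi$ be a skeleton of length $\le r$, let $\gamma=\gamma_\varphi$, and let $C\in D^b(\bG)$ satisfy $d_\varphi(C)\ne0$. There is a constant $c$ such that, for every nonzero module $N$, the complex $(C\otimes N^{(r)})_{min}$ has a term outside $\cP_\varphi$ in some degree $i\ge p^{r-1}m_\gamma(N)-c$.
\end{prop}

\begin{proof}
The set $\wt_\varphi(C)$ is nonempty by (\ref{eqn:nonzero}). Since $\Gr$ acts trivially on $N^{(r)}$,
$$\max\wt_\varphi(C\otimes N^{(r)})\ =\ \max\wt_\varphi(C)+p^r m_\gamma(N).$$
On the other hand, filter $(C\otimes N^{(r)})_{min}$ by its terms. By Proposition \ref{prop:dphi}, terms in $\cP_\varphi$ contribute no centered weights, and any other term in degree $i$ contributes centered weights at most $pi+b$.
\end{proof}

\section{A vanishing line for good filtration dimension}\label{sec:vanishing}

In this section, we construct complexes for which the bound of Proposition \ref{prop:lower} is nearly attained. The vanishing line of Proposition \ref{prop:line} is modeled on those of H.~Miller and C.~Wilkerson \cite{MW}, and our use of the norm follows G.~Kempf's treatment of instability \cite{K2}.

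We fix a normalized skeleton $\varphi$ and write $\gamma=\gamma_\varphi$. Define $\zeta\in\Hom(\Lambda,\bC^\times)$ by $\mu(\zeta)=e^{\pi i(\mu,\gamma)/p}$, so that $d_\varphi(C)=(\ch C)(\zeta)$. For $w\in W$, let $\Phi_w=\Phi^+\cap w(-\Phi^+)$, and let $\bU_w\subset\bU$ be the subgroup with roots $\Phi_w$.

\begin{prop}\label{prop:line}
Let $\eta=\gamma+\epsilon\rho^\vee$ with $\epsilon>0$. There exist a $\bB$-module $M$ and a constant $c$ such that:
\begin{enumerate}
\item $(\ch M)(\zeta)\ne0$;
\item for all $w$ and $n$, every weight $\theta$ of $H^n(\bU_w,M)$ satisfies $(\theta,\eta)\le c-pn$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\bV_s\subset\bU$ be generated by the root subgroups with $(\alpha,\eta)\ge2p^{-s}$. This is a normal subgroup of $\bB$. Let $E_s$ be the $\bB$-module of $(\bV_s)_{(1)}$-invariants in $St_1$. As a $\bU_{(1)}\bT$-module, $St_1$ is $k[\bU_{(1)}]$ twisted by a character \cite[II.3.18]{J}. So $E_s$ is $k[(\bU/\bV_s)_{(1)}]$ twisted by a character. Choose $m$ such that $p^m(\alpha,\eta)\ge p$ for all $\alpha\in\Phi^+$, and set
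$$M\ =\ E_0\otimes E_1^{(1)}\otimes\cdots\otimes E_{m-1}^{(m-1)} .$$

Up to a unit, $(\ch M)(\zeta)$ is the product of the numbers $1+z+\cdots+z^{p-1}$, where $z=e^{-\pi ip^s(\alpha,\gamma)/p}$, over the pairs $(s,\alpha)$ with $s<m$, $\alpha\in\Phi^+$ and $p^s(\alpha,\eta)<2$. For such a pair, $0\le p^s(\alpha,\gamma)<2$. So $z$ is not a primitive $p$-th root of unity, and (1) follows.

Put $\bV=\bV_s\cap\bU_w$, with Lie algebra $\mathfrak v$. The group scheme $\bV_{(1)}$ acts trivially on $E_s$, and $E_s$ is injective over $(\bU_w/\bV)_{(1)}$. The Lyndon--Hochschild--Serre spectral sequence therefore embeds $H^j((\bU_w)_{(1)},E_s)$, as a $\bT$-module, in $E_s\otimes H^j(\bV_{(1)},k)$. By \cite[I.9.20]{J}, $H^j(\bV_{(1)},k)$ is a $\bT$-subquotient of
$$\bigoplus_{2a+b=j}S^a(\mathfrak v^*)^{(1)}\otimes\textstyle\bigwedge^b(\mathfrak v^*).$$
Here $b\le|\Phi^+|$, and each root $\alpha$ of $\mathfrak v$ satisfies $p^{s+1}(\alpha,\eta)\ge2p$. Hence the weights $\theta$ of $H^j((\bU_w)_{(1)},E_s)^{(s)}$ satisfy $(\theta,\eta)\le c_s-pj$ for some constant $c_s$. The normalized Hochschild complex shows that the weights $\theta$ of $H^i(\bU_w,k)^{(m)}$ satisfy $(\theta,\eta)\le-pi$.

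Now apply the Lyndon--Hochschild--Serre spectral sequence to the first $m$ Frobenius kernels of $\bU_w$ in turn. At each stage, filter the cohomology of the kernel by one-dimensional $\bT\bU_w$-modules. We find that each weight of $H^n(\bU_w,M)$ is a sum of weights of the modules $H^{j_s}((\bU_w)_{(1)},E_s)^{(s)}$, for $s<m$, and of $H^i(\bU_w,k)^{(m)}$, where $i+\sum_s j_s=n$. This proves (2).
\end{proof}

To pass from $\bB$ to $\bG$, we use the Grothendieck--Cousin complex.

\begin{recollect}\label{rec:cousin}
{\rm(See \cite{K1}.)} Let $\bB^-$ be the Borel subgroup opposite to $\bB$. For $\nu$ dominant, $\nabla(\nu)=H^0(\bG/\bB^-,\mathcal L_\nu)$ has a resolution by (infinite dimensional) rational $\bB$-modules. Its term in degree $\ell$, for $0\le\ell\le|\Phi^+|$, is the sum of the local cohomology modules $H^\ell_{C_w}(\bG/\bB^-,\mathcal L_\nu)$ over the orbits $C_w=\bB w\bB^-/\bB^-$ of codimension $\ell$.
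\end{recollect}

The orbit $C_w\simeq\bB/\bT\bU_w$ is affine. At its $\bT$-fixed point, $\mathcal L_\nu$ has weight $w\nu$ and the normal space has weights $-\Phi_w$. Filtering by the order of the pole along $C_w$, we see that $H^\ell_{C_w}$ has an exhaustive ascending filtration whose quotients are modules $\ind_{\bT\bU_w}^\bB(w\nu-\sigma)$ with $\sigma\in\mathbb N\Phi_w$.

\begin{thm}\label{thm:X}
For each real number $R>|\gamma|$, there exist $X\in D^b(\bG)$ and a constant $c$ such that $d_\varphi(X)\ne0$ and
$$\tp(X\otimes N)\ \le\ \frac{R\,\|N\|}p+c\qquad\text{for every nonzero $\bG$-module }N.$$
\end{thm}

\begin{proof}
Choose $\epsilon$ so that $|\eta|\le R$, and let $M$ be as in Proposition \ref{prop:line}. We shall take $X=R\ind_\bB^\bG(M\otimes\chi)$ for a suitable $\chi\in\Lambda$. The Euler characteristic of this complex is $\mathsf I(e^\chi)$, where
$$\mathsf I(f)\ =\ \sum_{w\in W}w\Big(\frac{f\cdot\ch M}{\prod_{\alpha\in\Phi^+}(1-e^\alpha)}\Big),\qquad f\in\bC[\Lambda].$$
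Let $f=g\cdot\prod(1-e^\alpha)$, where the product runs over the $\alpha\in\Phi^+$ with $\alpha(\zeta)=1$, and where $g(\zeta)=1$ and $g$ vanishes to high order at the other points of $W\zeta$. The fraction is then regular at every point of $W\zeta$. It is nonzero at $\zeta$ and zero at the other points. So $\mathsf I(f)(\zeta)\ne0$, and by linearity $\mathsf I(e^\chi)(\zeta)\ne0$ for some $\chi$. We fix such a $\chi$ and replace $M$ by $M\otimes\chi$, which changes only the constant in Proposition \ref{prop:line}.

By (\ref{eqn:top}), we must bound the degrees $i$ for which
$$H^i(\bG,\nabla(\nu)\otimes X\otimes N)\ =\ H^i(\bB,\nabla(\nu)\otimes M\otimes N)$$
is nonzero for some dominant $\nu$. We apply Recollection \ref{rec:cousin} and Shapiro's lemma, and we filter $N$ by its weights. If this group is nonzero, then there exist $w\in W$, $n\ge i-|\Phi^+|$, $\sigma\in\mathbb N\Phi_w$, a weight $\mu$ of $N$ and a weight $\theta$ of $H^n(\bU_w,M)$ such that
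$$\theta+\mu+w\nu-\sigma\ =\ 0 .$$
The Hochschild complex shows that $\theta=\mu_0-\beta$, with $\mu_0$ a weight of $M$ and $\beta\in\mathbb N\Phi_w$. Set
$$\kappa\ =\ \beta+\sigma\ =\ w\nu+\mu+\mu_0 .$$
Since $\kappa$ is a sum of roots in $w(-\Phi^+)$, we have $(\kappa,w\nu)\le0$. Therefore $|\kappa|^2\le(\kappa,\mu+\mu_0)$, and so $|\kappa|\le\|N\|+\|M\|$. Since $\eta$ is dominant, Proposition \ref{prop:line}(2) gives
$$pn-c'\ \le\ (\beta,\eta)\ \le\ (\kappa,\eta)\ \le\ R\,(\|N\|+\|M\|),$$
with $c'$ independent of $\nu$ and $N$. This is the required bound.
\end{proof}

\section{Classifying the cells}\label{sec:classify}

We now compare the bounds of Proposition \ref{prop:lower} and Theorem \ref{thm:X}. The additivity of $a_Q$ allows us to discard their constants by passing to tensor powers.

\begin{prop}\label{prop:upper}
Let $X$ and $R$ be as in Theorem \ref{thm:X}, and let $Q$ be an indecomposable tilting module with $a_Q(X)\ne-\infty$. Then $a_Q(N)\le R\|N\|/p$ for every nonzero module $N$.
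\end{prop}

\begin{proof}
By Theorem \ref{thm:valuation}, for all $n\ge1$ we have
$$a_Q(X)+n\,a_Q(N)\ \le\ \tp(X\otimes N^{\otimes n})\ \le\ nR\|N\|/p+c .$$
Divide by $n$ and let $n$ tend to infinity.
\end{proof}

\begin{thm}\label{thm:formula}
Let $Q$ be an indecomposable tilting module, and let $\varphi$ be a normalized skeleton of length $\le r$ with $\cP_\varphi=\cP_Q$. Write $\gamma=\gamma_\varphi$. Then for every nonzero module $N$,
$$a_Q(N)\ \le\ \frac{m_\gamma(N)}p,\qquad\qquad a_Q(N^{(r)})\ =\ p^{r-1}m_\gamma(N).$$
\end{thm}

\begin{proof}
Apply Proposition \ref{prop:lower} with $C=Q$ to the modules $N^{\otimes n}$. This gives $n\,a_Q(N^{(r)})\ge np^{r-1}m_\gamma(N)-c$ for all $n$, and hence
\begin{equation}\label{eqn:lower}
a_Q(N^{(r)})\ \ge\ p^{r-1}m_\gamma(N).
\end{equation}

Let $R>|\gamma|$, and let $X$ be given by Theorem \ref{thm:X}. Since $d_\varphi(X\otimes Q)\ne0$, some term of $(X\otimes Q)_{min}$ lies outside $\cP_\varphi=\cP_Q$. So Proposition \ref{prop:upper} applies. Letting $R$ tend to $|\gamma|$, we obtain $a_Q(N')\le|\gamma|\,\|N'\|/p$ for all nonzero modules $N'$.

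Take $N'=N\otimes\nabla(m\gamma)^{(r)}$, where $m>0$ and $m\gamma\in\Lambda$, and put $t=p^rm$. The weights of $N$ are $W$-stable, and those of the second factor lie in the convex hull of $W(t\gamma)$. So $\|N'\|\le\max_\mu|\mu+t\gamma|$, the maximum being over the weights of $N$. Applying (\ref{eqn:lower}) to $\nabla(m\gamma)$ and using additivity, we get
$$p\,a_Q(N)\ \le\ |\gamma|\cdot\max_\mu|\mu+t\gamma|\ -\ t|\gamma|^2 .$$
We have $\gamma\ne0$, because $\cP_Q\neq0$. As $t\to\infty$, the right side therefore tends to $m_\gamma(N)$. This proves the inequality. Applied to $N^{(r)}$, it shows that (\ref{eqn:lower}) is an equality.
\end{proof}

By Proposition \ref{prop:ideals}(2), the following theorem is a restatement of Theorem \ref{thm:intro}.

\begin{thm}\label{thm:main}
\
\begin{enumerate}
\item For each indecomposable tilting module $Q$, there is a skeleton $\varphi$ with $\cP_\varphi=\cP_Q$. It is unique up to conjugacy, and it is distinguished.
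\item Every distinguished skeleton arises in this way.
\end{enumerate}
\end{thm}

\begin{proof}
Existence in (1) is Corollary \ref{cor:exists}. If $\varphi$ is normalized, Theorem \ref{thm:formula} gives
$$a_Q(\nabla(\lambda)^{(r)})\ =\ p^{r-1}(\lambda,\gamma_\varphi)$$
for all dominant $\lambda$ and all large $r$. So $Q$ determines $\gamma_\varphi$, and uniqueness follows from Proposition \ref{prop:digits}(1).

Suppose that a nontrivial good homomorphism $\sigma$ commutes with $\varphi$. For $m$ beyond the length of $\varphi$, let $\varphi^m$ be the skeleton obtained from $\varphi$ by placing $\sigma$ in position $m$. By Proposition \ref{prop:dphi}(2), $\cP_\varphi\subset\cP_{\varphi^m}$. Moreover, $d_{\varphi^m}(Q)$ tends to $d_\varphi(Q)>0$ as $m\to\infty$, so $Q\notin\cP_{\varphi^m}$ for large $m$. By maximality, $\cP_{\varphi^m}=\cP_Q$, which contradicts uniqueness. Hence $\varphi$ is distinguished.

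To prove (2), let $\varphi$ be a normalized distinguished skeleton of length $\le r$, and write $\gamma=\gamma_\varphi$. Choose $R>|\gamma|$, and let $X$ be given by Theorem \ref{thm:X}. For $m>0$ with $m\gamma\in\Lambda$, put $N=\nabla(m\gamma)^{(r)}$. Let $Q$ be an indecomposable summand of the top term of $(X\otimes N)_{min}$. By Theorem \ref{thm:valuation} and Proposition \ref{prop:lower},
\begin{equation}\label{eqn:topterm}
a_Q(X)+a_Q(N)\ =\ \tp(X\otimes N)\ \ge\ p^{r-1}m|\gamma|^2-c,
\end{equation}
with $c$ independent of $m$. In particular, $-\infty<a_Q(X)\le\tp(X)$.

Let $\varphi'$ be a normalized skeleton with $\cP_{\varphi'}=\cP_Q$, and write $\gamma'=\gamma_{\varphi'}$. Theorem \ref{thm:formula} gives $a_Q(N)\le p^{r-1}m(\gamma,\gamma')$. Together with (\ref{eqn:topterm}), this shows that
$$(\gamma,\gamma')\ \ge\ |\gamma|^2-c'/m,$$
with $c'$ independent of $m$. Next, apply Proposition \ref{prop:upper} to $\nabla(m'\gamma')^{(r')}$, where $m'>0$, $m'\gamma'\in\Lambda$ and $r'$ bounds the length of $\varphi'$. By Theorem \ref{thm:formula}, the result reads $|\gamma'|\le R$. Consequently,
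$$|\gamma-\gamma'|^2\ \le\ R^2-|\gamma|^2+2c'/m .$$
By choosing first $R$ close to $|\gamma|$ and then $m$ large, we can make $|\gamma-\gamma'|$ smaller than the constant $\delta$ of Proposition \ref{prop:digits}(2). Then $\varphi'$ is conjugate to $\varphi$, and so $\cP_\varphi=\cP_Q$.
\end{proof}

\begin{cor}\label{cor:criterion}
Let $T,T'$ be tilting modules. Then $T\in\langle T'\rangle$ if and only if $d_\varphi(T)=0$ for every distinguished skeleton $\varphi$ with $d_\varphi(T')=0$. Every thick ideal of $\cT$ is an intersection of ideals $\cP_\varphi$ with $\varphi$ distinguished.
\end{cor}

\begin{proof}
A thick ideal is the intersection of the ideals $\cP_Q$ over the indecomposable $Q$ which it does not contain. Now apply Theorem \ref{thm:main}(1).
\end{proof}

Combining Theorem \ref{thm:main} with the bijection between cells and $p$-cells proved for $p>h$ in \cite{AHR1}, we obtain the following.

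\begin{cor}
The antispherical right $p$-cells of the affine Weyl group are in bijection with the conjugacy classes of distinguished skeleta.
\end{cor}

\begin{ex}\label{ex:SLn}
Let $\bG=SL_n$ with $p>4n$. A skeleton is a semisimple $n$-dimensional representation of $SL_2\times SL_2\times\cdots$ whose simple summands are external tensor products of restricted simple modules. Such a summand is given by the sequence $\ul a=(a_0,a_1,\ldots)$ of the dimensions of its factors, almost all equal to $1$. The skeleton is distinguished precisely when no summand is repeated. Thus the cells of $SL_n$ correspond to the finite \emph{sets} $A$ of such sequences with
$$\sum_{\ul a\in A}\ \prod_s a_s\ =\ n .$$
Write $[a]_s$ for the $a$-dimensional restricted simple module of the $s$-th factor, and $1$ for the trivial module. For small $n$, the cells are indexed as follows, with $s\ge0$ and $t>s$:
\begin{align*}
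n=2:&\quad [2]_s;\\
n=3:&\quad [3]_s,\quad [2]_s\oplus1;\\
n=4:&\quad [4]_s,\quad [3]_s\oplus1,\quad [2]_s\otimes[2]_t,\quad [2]_s\oplus[2]_t .
\end{align*}
For $n=2$, Proposition \ref{prop:dphi} recovers the familiar cells $\{T(m):\ p^s-1\le m\le p^{s+1}-2\}$. For $n=4$, the last two families with $s=0$ give infinitely many cells whose modules are not projective over the first Frobenius kernel.
\end{ex}

\section{Questions and challenges}\label{sec:questions}

\begin{remark}
Let $Q$ and $Q'$ have skeleta $\varphi$ and $\varphi'$. Theorem \ref{thm:main} tells us that $Q'\in\langle Q\rangle$ if and only if $d_{\varphi'}(Q)\ne0$. We have not expressed this condition in terms of $\varphi$ and $\varphi'$ alone, as one would need to do in order to list all thick ideals combinatorially. Theorem \ref{thm:purity} suggests comparing it with the closure relations among the sets of commuting nilpotent sequences having a given skeleton. We do not know whether $Q'\in\langle Q\rangle$ implies that $\gamma_{\varphi'}\le\gamma_\varphi$ in the dominance order.
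\end{remark}

\begin{remark}
The conjectures of \cite{AHR2} also concern which highest weights lie in a given cell, by way of the Lusztig--Vogan bijection. We have not proved this finer statement. Our proof locates a module of each cell in the top term of an explicit complex, but does not identify its highest weight.
\end{remark}

\begin{remark}
The results of Sections \ref{sec:supports} and \ref{sec:valuation} hold in every characteristic, and the bound on $p$ enters only through Sections \ref{sec:skeleta} and \ref{sec:vanishing}. For $p<h$, one must restrict to $p$-nilpotent elements, and homomorphisms from $SL_2$ behave quite differently. What replaces distinguished skeleta in that range, even for $SL_n$?
\end{remark}

\end{document}
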